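\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\Delta}
\renewcommand{\d}{\delta}
\renewcommand{\l}{\lambda}

\title{\textbf{Distinction by orthogonal groups for $GL(n)$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a number field, and $\pi$ a cuspidal automorphic representation of $GL(n,\A_k)$. We prove that $\pi$ has a nonzero period over the orthogonal group of some quadratic form if and only if all its local components are metaplectic, i.e. induced from discrete series whose central characters are trivial at $-1$. This is Jacquet's conjecture on orthogonal periods, with the image of the metaplectic correspondence described by the local conditions of Flicker and Kazhdan. The quadratic form can be prescribed at finitely many places. We also obtain the local statement for generic representations, over every local field of characteristic zero.
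\end{abstract}

\section{Introduction}

Let $k$ be a number field with ring of adeles $\A$, and let $n\geq 2$. If $x$ is an invertible symmetric matrix of size $n$, we denote by $O_x$ the group of $g\in GL(n)$ such that ${}^tgxg=x$. When $x$ has entries in $k$, a cuspidal automorphic representation $\pi$ of $GL(n,\A)$ is called $O_x$-distinguished if
$$\int_{O_x(k)\backslash O_x(\A)}\varphi(h)dh\neq 0$$
for some $\varphi\in\pi$. Over a local field $F$, a representation of $GL(n,F)$ is called $O_x$-distinguished if it carries a nonzero $O_x(F)$-invariant linear form.

An irreducible generic representation of $GL(n,F)$ is a product $\D_1\times\dots\times\D_r$ of discrete series (essentially square-integrable representations), unique up to order. We call it \emph{metaplectic} if the central character of each $\D_i$ is trivial at $-1$. Our main result is the following.

\begin{thm*}
Let $\pi$ be a cuspidal automorphic representation of $GL(n,\A)$. The following are equivalent.
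\begin{enumerate}
\item $\pi$ is $O_x$-distinguished for some $x$.
\item Each $\pi_v$ is distinguished by some orthogonal group.
\item Each $\pi_v$ is metaplectic.
\end{enumerate}
Suppose that they hold. Let $S$ be a finite set of places, and for $v\in S$, let $x_v$ be such that $\pi_v$ is $O_{x_v}$-distinguished. Then $x$ can be chosen equivalent to $x_v$ over $k_v$ for all $v\in S$.
\end{thm*}

Jacquet conjectured in \cite{J} that the cuspidal representations distinguished by an orthogonal group are the lifts from the metaplectic double cover of $GL(n)$. Condition 3 is the description of these lifts given in \cite{F} for $n=2$, and in \cite{FK} in general, where such representations are called metic. For $n>2$, the global theorem of \cite{FK} carries additional hypotheses, and we neither use nor improve it. Thus our characterisation of distinction is unconditional, and it is Jacquet's statement in every case where the lifts are known to be described by Condition 3.

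For $n=2$ the conjecture is closely related to Waldspurger's non vanishing theorem for quadratic twists (\cite{Wal}, see also \cite{FH}). For larger $n$, Jacquet proposed a comparison of relative trace formulas. Its fundamental lemma was studied by Mao for $n=3$ (\cite{Mao}) and by Do for all $n$ (\cite{Do}), and Chinta and Offen gave evidence from Eisenstein series on $GL(3)$ (\cite{CO}). To our knowledge the comparison has not been completed. One difficulty is that local multiplicity one fails, so that orthogonal periods are not Euler products.

On the way we prove the local conjecture: over any local field of characteristic zero, a generic representation is distinguished by an orthogonal group if and only if it is metaplectic (Theorem \ref{local}). In odd residual characteristic, cuspidal representations were treated with type theory by Zou (\cite{Zou}), after tame cases such as \cite{HL}, and the Steinberg representation was treated by Wang and Zou (\cite{WZ}). These papers also compute multiplicities, which we do not. For products of cuspidal representations, the necessity of the condition is due to Valverde (\cite{V}).

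Our starting point is Matringe's study of the Steinberg representation in \cite{M}. There, the orbits on a flag variety which are not open are discarded by comparing modulus characters, and an invariant linear form is shown not to vanish on a submodule by a computation on an open orbit. We apply this to the split orthogonal group $H$ of $GL(2n)$, and to the representations
$$I(s)=\pi|\det|^{s/2}\times\pi|\det|^{-s/2}.$$
The closed $H$-orbit supports an invariant linear form $\ell$ on $I(-1)$, and the submodule of interest is the image of the intertwining operator $M(1)$. (For $\pi$ cuspidal and $p$-adic, the quotient by this submodule is a generalised Steinberg representation.) Locally, we compute $\ell\circ M(1)$ on functions supported in an open orbit. The result is the integral of a coefficient of $\pi$ over an orthogonal group of $GL(n)$ (Proposition \ref{nonzero}).

Globally, $\ell$ is an Euler product, so $\ell\circ M(s)$ has a pole at $s=1$ as soon as these local integrals are nonzero. We then integrate a truncated Eisenstein series over $H$, as Jacquet and Rallis did for the symplectic group in \cite{JR}. If $\pi$ has no orthogonal period, only the closed orbit contributes, and it contributes a term $\ell(M(s)f_s)/(s-1)$. This term has a double pole, whereas the Eisenstein series has a simple one, which is absurd. A variant with one exceptional place gives the distinction of $p$-adic discrete series (Proposition \ref{discrete}).

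The principle of deducing non vanishing from a pole is familiar from \cite{FH}. Poles of local and global intertwining periods are compared in \cite{MOY2} to obtain local-global principles for other symmetric pairs.

\section{Notations and standard facts}

In this section and the next, $F$ is a local field of characteristic zero, $G_n=GL(n,F)$, and we write $O_x$ for $O_x(F)$. We set $g^*={}^tg^{-1}$ and $\nu=|\det|$. Representations are smooth and complex. When $F$ is archimedean, they are Casselman--Wallach representations, tensor products are completed, and linear forms are continuous. Parabolic induction, denoted by $Ind$ or by $\times$, is normalised, and $\d_S$ is the modulus character of a group $S$. If $\D$ is a discrete series, $\omega_\D$ is its central character, and $e(\D)$ is the real number such that $\nu^{-e(\D)}\D$ is unitary.

Let $P$ be a standard parabolic subgroup of $G_n$, and $\sigma$ a representation of finite length of its Levi subgroup. The set $P\backslash G_n/O_x$ is finite. The first statement that we need is Mackey theory combined with Frobenius reciprocity: see Theorem 5.2 of \cite{BZ}, and Chapter 5 of \cite{War} for Bruhat's archimedean version.

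\begin{prop}\label{mackey}
If $Ind_P^{G_n}(\sigma)$ is $O_x$-distinguished, then there are $g\in G_n$ and $j\geq 0$ such that
$$Hom_S\big((\d_P^{1/2}\sigma)^g\otimes Sym^j(\mathcal N),\d_S\big)\neq 0.$$
Here $S=g^{-1}Pg\cap O_x$. If $F$ is archimedean, $\mathcal N$ is the complexified conormal space to the orbit at $Pg$. Otherwise $j=0$ and this factor is omitted.
\end{prop}

The second is the usual bound on the exponents of a representation induced from twists of tempered ones (see Chapters IV and XI of \cite{BW}). In the archimedean case, Jacquet modules are the coinvariants of the underlying Harish-Chandra modules.

\begin{prop}\label{exponents}
Let $\pi=\D_1\times\dots\times\D_r$ be a representation of $G_n$ with $\alpha\leq e(\D_i)\leq\beta$ for all $i$, and let $0<c\leq n$. On the normalised Jacquet module of type $(c,n-c)$, the eigencharacters of $diag(zI_c,I_{n-c})$ have absolute value $|z|^u$ with $u\geq c\alpha$. On that of type $(n-c,c)$, those of $diag(I_{n-c},zI_c)$ have absolute value $|z|^u$ with $u\leq c\beta$.
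\end{prop}

The third comes from the meromorphic continuation of integrals over open orbits (\cite{BD}, and \cite{MOY1} for all $F$).

\begin{prop}\label{open}
If each $\sigma_i$ is irreducible and $O_{x_i}$-distinguished, then $\sigma_1\times\dots\times\sigma_r$ is $O_x$-distinguished for $x=diag(x_1,\dots,x_r)$.
\end{prop}

Finally, suppose that $PgO_x$ is open. Then $S=g^{-1}Pg\cap O_x$ is a product of orthogonal groups, hence it is unimodular, and $\d_P$ is trivial on $gSg^{-1}$. For $\phi\in\mathcal C_c^\infty(O_x)$ and $\xi\in\sigma$, we denote by $f_{\phi,\xi}$ the element of $Ind_P^{G_n}(\sigma)$ supported in $PgO_x$ such that
\begin{equation}\label{section}
f_{\phi,\xi}(gh)=\int_S\phi(bh)\,\sigma(gbg^{-1})^{-1}\xi\,db,\qquad h\in O_x.
\end{equation}

\section{The local case}

\subsection{Orbits on Grassmannians}

In this paragraph the base field is any field of characteristic zero. Let $V$ be a non degenerate quadratic space. By Witt's theorem, two subspaces of $V$ are in the same $O(V)$-orbit if and only if they are isometric. Let $W$ be a subspace, and $R=W\cap W^\perp$ its radical. We denote by $N_R$ the unipotent radical of the stabiliser of $R$ in $O(V)$.

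\begin{LM}\label{stab}
The stabiliser of $W$ in $O(V)$ is
$$\big(GL(R)\times O(W/R)\times O(W^\perp/R)\big)\ltimes N_R.$$
The image of $N_R$ in $GL(W)\times GL(V/W)$ is the unipotent radical of the parabolic subgroup which stabilises $R$ and $R^\perp/W$.
\end{LM}
\begin{proof}
An isometry which stabilises $W$ stabilises $R$, so it belongs to $(GL(R)\times O(R^\perp/R))\ltimes N_R$. The first assertion follows, as $R^\perp/R$ is the orthogonal sum of $W/R$ and $W^\perp/R$. The group $N_R$ surjects onto
$$Hom(R^\perp/R,R)=Hom(W/R,R)\oplus Hom(W^\perp/R,R).$$
The first component gives the action on $W$. The second gives the action on $W^\perp$, which is dual to $V/W$.
\end{proof}

\subsection{Distinguished generic representations}

We first reduce the local problem to discrete series.

\begin{prop}\label{reduction}
Let $\pi=\D_1\times\dots\times\D_r$ be irreducible and generic. It is $O_x$-distinguished if and only if $x$ is equivalent to a matrix $diag(x_1,\dots,x_r)$ such that each $\D_i$ is $O_{x_i}$-distinguished.
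\end{prop}
\begin{proof}
One direction is Proposition \ref{open}. For the other, we may assume that $r\geq 2$ and $e(\D_1)\geq\dots\geq e(\D_r)$. Set $\sigma_1=\D_1$, a representation of $G_a$, and $\sigma_2=\D_2\times\dots\times\D_r$, a representation of $G_b$. Proposition \ref{mackey} applied to $\sigma_1\times\sigma_2$ provides a subspace $W$ of $F^n$ of dimension $a$, with stabiliser $S$, and an integer $j$. Suppose that the radical $R$ of $W$ has dimension $c>0$.

Choose an isotropic subspace $R'$ in duality with $R$. Let $h(z)\in S$ act by $z$ on $R$, by $z^{-1}$ on $R'$, and trivially on $(R+R')^\perp$. If $F$ is archimedean, we take $z$ real and positive. The conormal space to the orbit of $W$ is $Sym^2(R)$, on which $N_R$ acts trivially and $h(z)$ acts by $z^2$. By Lemma \ref{stab}, the linear form of Proposition \ref{mackey} therefore factors through the Jacquet module of $\sigma_1\otimes\sigma_2$ for the parabolic subgroup $P'$ of $G_a\times G_b$ of type $((c,a-c),(b-c,c))$. At $h(z)$ one has
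$$\d_P^{1/2}=|z|^{cn/2},\qquad \d_{P'}^{1/2}=|z|^{c(n/2-c)},\qquad \d_S=|z|^{c(n-c-1)}.$$
Hence $h(z)$ has an eigencharacter $\chi$ on the normalised Jacquet module such that
$$\chi(z)|z|^cz^{2j}=1.$$
In particular $|\chi(z)|=|z|^u$ with $u<0$. But Proposition \ref{exponents} gives $u\geq c(e(\D_1)-e(\D_2))\geq 0$, a contradiction.

Thus $W$ is non degenerate, its orbit is open, and $\sigma_1\otimes\sigma_2$ is distinguished by $S=O(W)\times O(W^\perp)$. We conclude by induction on $r$.
\end{proof}

We will need distinction in a more concrete form. For $p$-adic discrete series, the following statement is contained in Theorem 6.4.1 of \cite{SV} (see also \cite{Zh}), and we recall the argument.

\begin{prop}\label{coefficient}
Let $\pi$ be irreducible, generic and $O_x$-distinguished. Then $\pi$ has a coefficient which is integrable on $O_x$, with nonzero integral.
\end{prop}
\begin{proof}
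Suppose first that $\pi=\D$ is a discrete series. As $\nu$ is trivial on $O_x$, we may take $\D$ unitary. Notice that $\omega_\D(-1)=1$, because $-1\in O_x$. This settles the case of $G_1$.

If $F$ is archimedean, the remaining case is that of a discrete series of $GL(2,\R)$, of weight $\kappa\geq 2$. It has no $SO(2)$-fixed vector, so $x$ is indefinite. We may then assume that the elements of $O_x$ of determinant $1$ are the matrices $\pm diag(e^u,e^{-u})$. On these, the diagonal coefficient of a unit vector of weight $\kappa$ equals $(\cosh u)^{-\kappa}$. It vanishes on matrices of negative determinant, so its integral is finite and positive.

Let $F$ be $p$-adic, and $Z$ be the center of $G_n$. We use two facts. The Harish-Chandra function $\Xi$ of $G_n$ is integrable on $O_x$ (\cite{GO}). If $\mu$ is an $O_x$-invariant linear form on $\D$ and $v\in\D$, then $|\mu(\D(g)v)|$ is square-integrable on $ZO_x\backslash G_n$ (\cite{KT}). Take $\mu$ and $v$ with $\mu(v)\neq 0$, and set $c(g)=\langle v,\D(g)v\rangle$. For suitable measures,
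$$\int_{ZO_x\backslash G_n}\Big(\int_{O_x}|c(hg)|dh\Big)^2dg=\int_{O_x}\int_{Z\backslash G_n}|c(hg)c(g)|\,dg\,dh.$$
This is finite, because the inner integral on the right is a smooth coefficient of $L^2(Z\backslash G_n)$, hence is bounded by a multiple of $\Xi(h)$ (\cite{CHH}). So $c(g)\mu(\D(g)v)$ is integrable on $Z\backslash G_n$.

By Schur orthogonality, $v$ is a nonzero multiple of $\int_{Z\backslash G_n}c(g)\D(g)v\,dg$. If $K_0$ is a compact open subgroup fixing $v$, the partial integrals over left $K_0$-stable compact sets lie in the finite dimensional space $\D^{K_0}$. We can thus apply $\mu$ under the integral, and we get
$$0\neq\int_{ZO_x\backslash G_n}\Big(\int_{O_x}c(hg)dh\Big)\mu(\D(g)v)dg.$$
The inner integral is then nonzero for some $g$, and its complex conjugate is the integral of a coefficient of $\D$.

In general, write $\pi=Ind_P^{G_n}(\sigma)$ with $\sigma=\D_1\otimes\dots\otimes\D_r$. We may assume that $x=diag(x_1,\dots,x_r)$ as in Proposition \ref{reduction}. Then $PO_x$ is open, with $S=\prod_iO_{x_i}$. Take $\xi\in\sigma$ and $\xi'\in\sigma^\vee$ whose coefficient is integrable on $S$ with nonzero integral. Computing the duality between $\pi$ and $\pi^\vee$ on the open orbit $S\backslash O_x$, we find
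$$\langle\pi(h)f_{\phi,\xi},f_{\phi',\xi'}\rangle=\int_{O_x}\int_S\phi'(h')\phi(bh'h)\langle\sigma(b)^{-1}\xi,\xi'\rangle\,db\,dh'.$$
This function of $h$ is integrable on $O_x$, with integral $\int\phi\cdot\int\phi'\cdot\int_S\langle\sigma(b)^{-1}\xi,\xi'\rangle db$. It is nonzero for suitable $\phi$ and $\phi'$.
\end{proof}

\subsection{Non vanishing of the linear form attached to the closed orbit}\label{closed}

The following notations will also be used over $k$ and $\A$. Let $G=GL(2n)$, and from now on let $P$ be its standard parabolic subgroup of type $(n,n)$. It is the stabiliser of the span $L$ of the first $n$ basis vectors. We set
$$w=\begin{pmatrix}&I_n\\ I_n&\end{pmatrix},\qquad u(X)=\begin{pmatrix}I_n&X\\ &I_n\end{pmatrix},\qquad m(g)=\begin{pmatrix}g&\\ &g^*\end{pmatrix},$$
and $H=O_w$. The group $Q=P\cap H$ consists of the matrices $m(g)u(A)$ with $A$ antisymmetric, and $\d_Q(m(g))=\nu(g)^{n-1}$. Let $K$ be the standard maximal compact subgroup of $G$, and $K_H=K\cap H$, so that $H=QK_H$. We define the function $t$ on $G$ by
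$$t(u(X)diag(g_1,g_2)\kappa)=\tfrac12\log\big(\nu(g_1)/\nu(g_2)\big),\qquad\kappa\in K.$$
We identify the coset $Pg$ with the subspace $g^{-1}L$. We denote by $\Omega_x$ the open $(P,H)$-double coset consisting of those $g$ for which $g^{-1}L$ has a Gram matrix equivalent to $x$.

Let $\pi$ be an irreducible generic unitary representation of $G_n$, and $I(s)=\nu^{s/2}\pi\times\nu^{-s/2}\pi$. For $f\in I(1)$, we denote by $f_s=e^{(s-1)t}f$ the corresponding flat section. The intertwining operator $M(s):I(s)\to I(-s)$ is the meromorphic continuation of
$$M(s)f_s(g)=\iota\int f_s(wu(X)g)dX,$$
where $\iota$ swaps the factors of $\pi\otimes\pi$. It is holomorphic for $Re(s)\geq 1$, because the discrete series $\D_i$ occurring in $\pi$ satisfy $|e(\D_i)|<1/2$.

As $g\mapsto\pi(g^*)$ is isomorphic to $\pi^\vee$, there is up to scaling a unique nonzero linear form $\l$ on $\pi\otimes\pi$ which is invariant under all $\pi(g)\otimes\pi(g^*)$. In particular $\l\circ\iota=\pm\l$. For any $s$ and $f\in I(s)$, we set
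$$\ell(f)=\int_{K_H}\l(f(\kappa))d\kappa.$$
For $s=-1$, this is the $H$-invariant linear form given by integration over the closed orbit $Q\backslash H$.

\begin{prop}\label{nonzero}
If $\pi$ is $O_x$-distinguished, there is $f\in I(1)$ supported in $\Omega_x$ such that $\ell(M(1)f)\neq 0$.
\end{prop}
\begin{proof}
For $f\in I(1)$ and $Re(s)$ large, we have
\begin{equation}\label{double}
\ell(M(s)f_s)=\pm\int_{K_H}\int e^{(s-1)t(wu(X))}\l(f(wu(X)\kappa))\,dX\,d\kappa.
\end{equation}
Notice that $t(wu(X))\leq 0$. Hence if the double integral converges absolutely at $s=1$, it is continuous for $Re(s)\geq 1$ and holomorphic for $Re(s)>1$, so that (\ref{double}) holds at $s=1$. We now compute it at $s=1$, up to positive constants, for $f$ supported in $\Omega_x$. The same computation with absolute values will give the convergence for our choice of $f$.

Write $X=Y+A$, with $Y$ symmetric and $A$ antisymmetric. The subspace attached to $wu(X)$ is $\{(-Xb,b),\ b\in F^n\}$, and its Gram matrix is $-2Y$. Set $y=-x/2$ and $\eta=wu(y)$. Then only the matrices $Y=g^{-1}yg^*$ contribute, where $g$ runs through $O_x^*\backslash G_n$ and $O_x^*=\{a^*,\ a\in O_x\}$. For these,
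$$wu(Y)=m({}^tg)\,\eta\,m(g),\qquad dY=\nu(g)^{-n-1}dg.$$
On the other hand $\l(f(m({}^tg)g'))=\nu(g)^{n+1}\l(f(g'))$ for $g'\in G$, so the powers of $\nu(g)$ cancel. Moreover $dg\,dA\,d\kappa$ is a Haar measure on $H$ in the coordinates $m(g)u(A)\kappa$. Our integral is thus
\begin{equation}\label{unfolded}
\int_{C\backslash H}\l(f(\eta h))dh,\qquad C=m(O_x^*).
\end{equation}

The stabiliser of $W=\eta^{-1}L$ in $H$ is $S=O(W)\times O(W^\perp)$, with $W^\perp=\{(yb,b),\ b\in F^n\}$. The group $C$ is contained in $S$ and projects isomorphically onto $O(W^\perp)$, so $S=O(W)\rtimes C$. For $b\in S$, let $\sigma(b)$ be the action of $\eta b\eta^{-1}\in P$ on $\pi\otimes\pi$. The group $O(W)$ acts by the operators $\pi(a)\otimes 1$, for $a\in O_x$. The group $C$ fixes $\l$, because $\eta m(a^*)\eta^{-1}=m(a)$ for $a\in O_x$.

Now take for $f$ the function $f_{\phi,\xi}$ of (\ref{section}), attached to the open double coset $P\eta H=\Omega_x$. Then (\ref{unfolded}) becomes
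$$\int_{C\backslash H}\int_S\phi(bh)\l(\sigma(b)^{-1}\xi)\,db\,dh=\int_H\phi(h)dh\cdot\int_{O_x}\l\big((\pi(a)^{-1}\otimes 1)\xi\big)da.$$
Every coefficient of $\pi$ is of the form $g\mapsto\l((\pi(g)\otimes 1)\xi)$ for a pure tensor $\xi$. By Proposition \ref{coefficient}, we can choose $\xi$ such that the last integral is absolutely convergent and nonzero. It remains to take $\phi$ with nonzero integral.
\end{proof}

For a discrete series which is not yet known to be distinguished, we have the following substitute.

\begin{LM}\label{inverse}
Let $F$ be $p$-adic, and $\pi$ be a unitary discrete series. There is a section $f_s\in I(s)$, holomorphic near $s=1$, such that $M(s)f_s=(s-1)f'_{-s}$ for a flat section $f'$ with $\ell(f'_{-1})\neq 0$.
\end{LM}
\begin{proof}
Restriction to the closed orbit, followed by $\l$, maps $I(-1)$ onto the space of smooth densities on $Q\backslash H$. Hence there is a flat section $f'$ with $\ell(f'_{-1})\neq 0$. It is enough to show that $M(s)^{-1}$ has a simple pole at $s=1$.

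Let $\Lambda_s$ be the Whittaker functional on $I(s)$ given by the Jacquet integral. It is entire and nonzero for all $s$. By \cite{Sh}, one has $\Lambda_s\circ M(s)^{-1}=c(s)\Lambda_{-s}$, where $c(s)$ is equal to $L(1-s,\pi^\vee\times\pi)/L(s,\pi\times\pi^\vee)$ up to an entire function without zeros. Thus $c(s)$ has a simple pole at $s=1$.

The leading Laurent coefficient of $M(s)^{-1}$ at $s=1$ is a nonzero intertwining operator with values in the standard module $I(1)$. By \cite{JS83}, $\Lambda_1$ vanishes on no nonzero submodule of $I(1)$. So $M(s)^{-1}$ and $c(s)$ have poles of the same order.
\end{proof}

\section{The global case}

\subsection{The period of a truncated Eisenstein series}

Let $\pi$ be a cuspidal automorphic representation of $GL(n,\A)$. Twisting by a power of $\nu$ does not affect our statements, so we take $\pi$ unitary. We define $I(s)$, $M(s)$ and $\ell$ over $\A$ as in Section \ref{closed}, with
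$$\l(\varphi_1\otimes\varphi_2)=\int_{GL(n,k)\backslash GL(n,\A)^1}\varphi_1(g)\varphi_2(g^*)dg.$$
This linear form is nonzero, because by multiplicity one, the functions $\varphi_2(g^*)$ make up the complex conjugate of the space of $\pi$. By local uniqueness it is a product of local forms $\l_v$, hence $\ell$ is the product of the $\ell_v$.

Let $S$ be a finite set of places containing the archimedean ones and those where $\pi$ ramifies. Let $f_s=\otimes_vf_{v,s}$, with $f_{v,s}$ the normalised spherical section for $v\notin S$. Up to normalisation of measures, the Gindikin--Karpelevich formula gives
\begin{equation}\label{euler}
\begin{split}
M(s)f_s&=r^S(s)\bigotimes_{v\in S}M_v(s)f_{v,s}\otimes\bigotimes_{v\notin S}f_{v,-s},\\
\ell(M(s)f_s)&=r^S(s)\prod_{v\in S}\ell_v(M_v(s)f_{v,s}),
\end{split}
\end{equation}
where $r^S(s)=L^S(s,\pi\times\pi^\vee)/L^S(s+1,\pi\times\pi^\vee)$. By \cite{JS81}, $r^S(s)$ has a simple pole at $s=1$.

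We also view sections as complex valued functions on $P(k)\backslash G(\A)$, and we consider the Eisenstein series $E(f_s)(g)=\sum_{\gamma\in P(k)\backslash G(k)}f_s(\gamma g)$. We use the following facts, for which we refer to \cite{A} and \cite{MW}, and to \cite{L} for sections which are not $K$-finite.

The series $E(f_s)$ continues meromorphically. Its constant term along $P$ is $f_s+M(s)f_s$, and its other proper standard constant terms vanish. The order of a pole of $E(f_s)$ is at most that of its constant term. For $T>0$ large, the truncated series $\Lambda^TE(f_s)$ is a meromorphic family of rapidly decreasing functions on $G(k)\backslash G(\A)^1$, with poles of order at most those of $E(f_s)$. For $Re(s)$ large,
\begin{equation}\label{trunc}
\Lambda^TE(f_s)(g)=\sum_{\gamma\in P(k)\backslash G(k)}\Phi_s(\gamma g),\qquad \Phi_s=\mathbf 1_{t\leq T}\,f_s-\mathbf 1_{t>T}\,M(s)f_s.
\end{equation}

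We say that a flat section $f$ is \emph{negligible} if the following holds for each $\gamma\in G(k)$ such that $\gamma^{-1}L$ is non degenerate, with Gram matrix $x$: either $\pi$ is not $O_x$-distinguished, or $f$ vanishes on $\gamma H(\A)$.

\begin{prop}\label{period}
There is $c>0$ such that for every negligible flat section $f$,
$$\int_{H(k)\backslash H(\A)}\Lambda^TE(f_s)(h)dh=c\left(\frac{e^{(s+1)T}}{s+1}\,\ell(f_s)-\frac{e^{(1-s)T}}{s-1}\,\ell(M(s)f_s)\right).$$
\end{prop}
\begin{proof}
The group $H(\A)$ is contained in $G(\A)^1$, and $H(k)\backslash H(\A)$ has finite volume because $n\geq 2$. Both sides are thus meromorphic, and we may take $Re(s)$ large.

We first check that we can unfold. Let $\|\cdot\|$ be a height on $G(\A)$, and $\|g\|_P=\inf_{p\in P(k)}\|pg\|$. Cusp forms are rapidly decreasing, and in the direction of the center of the Levi subgroup, $\Phi_s$ behaves like $e^{(n+s)t}$ for $t\leq T$, and like $e^{(n-s)t}$ for $t>T$. Hence for any $N$, if $Re(s)$ is large enough, then $|\Phi_s(g)|\ll\|g\|_P^{-N}$ on $G(\A)^1$. Therefore
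$$\sum_{\gamma\in P(k)\backslash G(k)}|\Phi_s(\gamma g)|\ll\sum_{\gamma\in G(k)}\|\gamma g\|^{-N},$$
and the right side is bounded in $g$ when $N$ is large. By (\ref{trunc}), our integral is the absolutely convergent sum
$$\sum_{\gamma\in P(k)\backslash G(k)/H(k)}\int_{H_W(k)\backslash H(\A)}\Phi_s(\gamma h)dh,$$
where $H_W$ is the stabiliser of $W=\gamma^{-1}L$. Let $R$ be the radical of $W$.

Suppose that $0\neq R\neq W$. We integrate first over $N_R(k)\backslash N_R(\A)$, which does not change $t(\gamma h)$. By Lemma \ref{stab}, we obtain a constant term of a cusp form on $GL(n)\times GL(n)$ along a proper parabolic subgroup. So these orbits do not contribute.

Suppose that $R=0$, and let $x$ be the Gram matrix of $W$ in the basis $(\gamma^{-1}e_i)_{i\leq n}$. We claim that $t(\gamma h)\leq 0$ for all $h\in H(\A)$. Indeed $e^{-t(\gamma h)}=\prod_v\|p_v\|_v$, where $p=(\gamma h)^{-1}(e_1\wedge\dots\wedge e_n)$ and the norms are the standard $K_v$-invariant ones. The bilinear form $\wedge^nw$ is given by a signed permutation matrix, and it takes the value $\det(x)$ at $(p_v,p_v)$. Thus $|\det(x)|_v\leq\|p_v\|_v^2$ for all $v$, and the claim follows from the product formula.

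Hence $\Phi_s=f_s$ on $\gamma H(\A)$. If $f$ does not vanish there, then $\pi$ is not $O_x$-distinguished. We integrate first over the factor $O(W)$ of $H_W$. This gives an $O_x$-period of an element of $\pi$, which is zero. So the open orbits do not contribute either.

There remains the orbit of totally isotropic subspaces, for which $\gamma=1$ and $H_W=Q$. We use the decomposition $H(\A)=Q(\A)K_H$, and the equalities $t(m(g))=\log\nu(g)$ and $\d_P^{1/2}\d_Q^{-1}(m(g))=\nu(g)$. The contribution is
$$c\left(\ell(f_s)\int_{-\infty}^Te^{(s+1)t}dt-\ell(M(s)f_s)\int_T^{+\infty}e^{(1-s)t}dt\right),$$
which is the announced formula.
\end{proof}

We will only use the following consequence.

\begin{prop}\label{pole}
Let $f_s$ be a finite linear combination of negligible flat sections, with coefficients holomorphic near $s=1$. Let $d\geq 0$ be such that $(s-1)^dM(s)f_s$ is holomorphic at $s=1$. Then $(s-1)^d\ell(M(s)f_s)$ vanishes at $s=1$.
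\end{prop}
\begin{proof}
The constant term of $(s-1)^dE(f_s)$ is holomorphic at $s=1$. Hence so are $(s-1)^d\Lambda^TE(f_s)$ and its integral over $H(k)\backslash H(\A)$. By Proposition \ref{period}, $(s-1)^{d-1}\ell(M(s)f_s)$ is holomorphic at $s=1$.
\end{proof}

\subsection{Distinction of discrete series}

In this paragraph we complete the local theory. The sign $\omega_\D(-1)$ enters through the next lemma.

\begin{LM}\label{globalise}
Let $F$ be $p$-adic, and $\D$ a discrete series of $G_n$ with $\omega_\D(-1)=1$. There are a number field $k$, a place $v_0$ with $k_{v_0}=F$, and a unitary cuspidal automorphic representation $\pi$ of $GL(n,\A)$, such that $\pi_{v_0}$ is an unramified twist of $\D$, and $\pi_v$ is distinguished by some orthogonal group for all $v\neq v_0$.
\end{LM}
\begin{proof}
By Krasner's lemma and weak approximation, we can choose $k$ totally real with $k_{v_0}=F$. Let $v_1\neq v_0$ be a finite place of odd residual characteristic.

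We first find a distinguished cuspidal representation $\rho$ of $GL(n,k_{v_1})$. Let $Z$ be the center of this group, $I^+$ its standard pro-unipotent Iwahori subgroup, $\varpi$ a uniformiser, and $\psi$ a non trivial additive character of the residue field. Let $\chi$ be the character of $ZI^+$ which is trivial on $Z$, and is given on $I^+$ by
$$\chi(g)=\psi(g_{1,2}+\dots+g_{n-1,n}+\varpi^{-1}g_{n,1}).$$
The representation compactly induced from $\chi$ is a finite sum of irreducible cuspidal representations (\cite{KL}). Let $x_1$ be the antidiagonal matrix with ones on the antidiagonal. The involution $g\mapsto x_1g^*x_1$ stabilises $I^+$ and inverts $\chi$, which has odd order. Hence $\chi$ is trivial on $ZI^+\cap O_{x_1}=\pm(I^+\cap O_{x_1})$. By Mackey theory, one of the summands $\rho$ is $O_{x_1}$-distinguished. Its central character is trivial.

Let $D$ be the division algebra over $k$ of index $n$, with invariants $1/n$ at $v_0$, $-1/n$ at $v_1$, and $0$ elsewhere. Let $\D'$ and $\rho'$ be the finite dimensional representations of $D_{v_0}^\times$ and $D_{v_1}^\times$ attached to $\D$ and $\rho$ by the Jacquet--Langlands correspondence. Let $K_f$ be the group of units of the profinite completion of a maximal order of $D$. Let $\tau$ be the representation of $K_f$ obtained from $\D'\otimes\rho'$. It is trivial on $-1$.

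The group $\Gamma=D^\times\cap K_f$ acts properly discontinuously on the connected manifold
$$\mathcal X=GL(n,k\otimes\R)/\R_{>0}K_\infty,$$
where $K_\infty$ is maximal compact. An element which acts trivially is central, and is a unit of $k$ with the same absolute value at all real places, so it is $\pm 1$. Any other element fixes a nowhere dense set. Thus some non empty open subset of $\mathcal X$ is disjoint from its translates under $\Gamma-\{\pm 1\}$. As $\tau(-1)=1$, there is then a nonzero $\Gamma$-equivariant continuous function from $\mathcal X$ to the space of $\tau$.

The quotient $D^\times\R_{>0}\backslash D_\A^\times$ is compact. Hence its $L^2$-space has an irreducible summand $\pi'$ which is spherical outside $\{v_0,v_1\}$, including at the real places, and whose restriction to $K_f$ has a constituent in common with $\tau$. For $v=v_0$ and $v=v_1$, the units of the maximal order form a normal subgroup of $D_v^\times$ with quotient $\Z$. By Clifford theory, $\pi'_{v_0}$ and $\pi'_{v_1}$ are unramified twists of $\D'$ and $\rho'$.

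Let $\pi$ be the global Jacquet--Langlands transfer of $\pi'$ (\cite{Bad}). It is cuspidal because $\rho$ is, and its components at $v_0$ and $v_1$ are then unramified twists of $\D$ and $\rho$. Such twists do not affect distinction. The other components are products of unramified characters, which are distinguished by Proposition \ref{open}.
\end{proof}

\begin{prop}\label{discrete}
Let $F$ be a local field of characteristic zero, and $m\geq 1$. A discrete series $\D$ of $G_m$ is distinguished by some orthogonal group if and only if $\omega_\D(-1)=1$.
\end{prop}
\begin{proof}
The condition is necessary as $-1$ belongs to every orthogonal group, and it is clearly sufficient for $m=1$. For $GL(2,\R)$ and $x$ indefinite, the coefficients of $\D$ decay exponentially on $O_x$. Integrating them gives continuous invariant linear forms, and we saw in the proof of Proposition \ref{coefficient} that one of them is nonzero when $\omega_\D(-1)=1$.

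Let $F$ be $p$-adic, $m=n\geq 2$ and $\omega_\D(-1)=1$. Take $\pi$ as in Lemma \ref{globalise}, and suppose that $\D$ is distinguished by no orthogonal group. Then $\pi$ has no nonzero orthogonal period, so every flat section is negligible.

Take $S$ as in (\ref{euler}), containing $v_0$. For $v\in S-\{v_0\}$, Proposition \ref{nonzero} gives a flat section $f_v$ with $\ell_v(M_v(1)f_v)\neq 0$. At $v_0$, take the section of Lemma \ref{inverse}. In (\ref{euler}), the factor $s-1$ coming from $v_0$ cancels the simple pole of $r^S(s)$. Hence $M(s)f_s$ is holomorphic at $s=1$, and $\ell(M(s)f_s)$ does not vanish there. This contradicts Proposition \ref{pole} with $d=0$.
\end{proof}

Together with Proposition \ref{reduction}, this gives the local result.

\begin{thm}\label{local}
Let $F$ be a local field of characteristic zero. An irreducible generic representation of $GL(n,F)$ is distinguished by some orthogonal group if and only if it is metaplectic.
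\end{thm}

\subsection{Distinction of cuspidal automorphic representations}

A nonzero $O_x$-period on $\pi$ is nonzero on some pure tensor, so it gives a nonzero invariant linear form on each $\pi_v$. In the theorem of the introduction, Condition 1 thus implies Condition 2, and Conditions 2 and 3 are equivalent by Theorem \ref{local}. It remains to prove the following statement.

\begin{thm}\label{global}
Let $\pi$ be a cuspidal automorphic representation of $GL(n,\A)$, each local component of which is distinguished by some orthogonal group. Let $S$ be a finite set of places, and suppose that $\pi_v$ is $O_{x_v}$-distinguished for $v\in S$. Then $\pi$ is $O_x$-distinguished for some $x$ over $k$ which is equivalent to $x_v$ for all $v\in S$.
\end{thm}
\begin{proof}
By the hypothesis, we may enlarge $S$ so that it contains the archimedean places and those where $\pi$ ramifies. For $v\in S$, Proposition \ref{nonzero} gives $f_v$ supported in $\Omega_{x_v}$, with $\ell_v(M_v(1)f_v)\neq 0$. Let $f$ be the flat section with these components, which is spherical outside $S$.

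Suppose that the conclusion is false. Let $\gamma\in G(k)$ be such that $\gamma^{-1}L$ is non degenerate, with Gram matrix $x$. If $x$ is equivalent to $x_v$ for all $v\in S$, then $\pi$ is not $O_x$-distinguished. Otherwise $\gamma H(k_v)$ does not meet $\Omega_{x_v}$ for some $v\in S$, and $f$ vanishes on $\gamma H(\A)$. Hence $f$ is negligible.

By (\ref{euler}), $(s-1)M(s)f_s$ is holomorphic at $s=1$, and the value of $(s-1)\ell(M(s)f_s)$ at this point is
$$Res_{s=1}r^S(s)\cdot\prod_{v\in S}\ell_v(M_v(1)f_v)\neq 0.$$
This contradicts Proposition \ref{pole} with $d=1$.
\end{proof}

\begin{rem}
By Proposition \ref{open}, a generic spherical representation is $O_x$-distinguished for every $x$. In Theorem \ref{global}, one can thus force $\det(x)$ to have odd valuation at any finite number of unramified places. So if $\pi$ has one nonzero orthogonal period, it has nonzero periods for infinitely many inequivalent forms. If moreover $k$ is totally real and $\pi$ is spherical at infinity, these forms can be taken totally positive definite.
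\end{rem}

\end{document}
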